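# VC-density equals dp-rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** In an NIP theory, the realizations of a partial type of dp-rank $k$ have at most $n^{k+o(1)}$ different $\varphi$-types over any $n$ parameters, for every formula $\varphi$. Hence VC-density equals dp-rank. In particular, dp-minimal theories have VC-density one, which answers a question of Kaplan, Onshuus and Usvyatsov. It also follows that the VC-density function of a theory is linear and integer-valued whenever it is finite.

## 1. Introduction

Let $\pi(x)$ be a partial type in finitely many variables, with its parameters named by constants. For a formula $\varphi(x,y)$, a model $M$ and a finite $B\subseteq M^y$, put
$$S^\pi_\varphi(B)=\big\{\{b\in B: M\models\varphi(a,b)\} : a\in\pi(M)\big\}.$$
The *VC-density* $\mathrm{vc}(\pi)$ is the infimum of the $r\ge0$ such that $|S^\pi_\varphi(B)|=O_\varphi(|B|^r)$ for every $\varphi$. The *dp-rank* $\mathrm{dp}(\pi)$ is the supremum of the $r\in\mathbb N$ for which there are $a\models\pi$ and $r$ mutually indiscernible sequences, none indiscernible over $a$. Write $\mathrm{vc}^T(m)$ for the VC-density of $x=x$ when $|x|=m$.

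**Previous results.** The inequality $\mathrm{dp}(\pi)\le \mathrm{vc}(\pi)$ is known, and equality holds if $B$ is restricted to indiscernible sequences [KOU, GH]. Kaplan, Onshuus and Usvyatsov [KOU] asked whether dp-minimal theories have VC-density one, and noted that additivity of VC-density was open. Chernikov and Jiang [CJ] record as a well-known open problem whether VC-density is bounded by *any* function of dp-rank.

Upper bounds were known for particular classes:

- $\mathrm{vc}^T(m)=m$ for weakly o-minimal theories [A1], strongly minimal theories [A2] and algebraically closed valued fields [BP].
- $\mathrm{vc}^T(m)\le 2m-1$ for $\mathbb Q_p$ [A1].
- $\mathrm{vc}^T(2)=2$ for VC-minimal theories [Gu].
- The edge relation of a monadically dependent graph class has $n^{1+o(1)}$ traces on $n$ vertices [DMMPT].

We settle the general problem.

**Theorem 1.1.** *Let $T$ be a theory, not necessarily complete, and let $k\in\mathbb N$. Suppose every completion of $T$ is NIP and satisfies $\mathrm{dp}(\pi)\le k$. Then for every $\varphi(x,y)$ and $\varepsilon>0$ there is $C$ such that*
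$$|S^\pi_\varphi(B)|\le C|B|^{k+\varepsilon}$$
*for all $M\models T$ and all nonempty finite $B\subseteq M^y$.*

**Corollary 1.2.**

1. *In a complete NIP theory, $\mathrm{vc}(\pi)=\mathrm{dp}(\pi)$ for every $\pi$.*
2. *For every complete one-sorted theory, $\mathrm{vc}^T(m)=m\cdot\mathrm{vc}^T(1)\in\mathbb N\cup\{\infty\}$ for all $m\geq1$.*
3. *Every dp-minimal theory has $\mathrm{vc}^T(m)=m$. This includes all VC-minimal theories, $\mathbb Q_p$, and all monadically NIP theories with infinite models.*

Part 1 combines the theorem with the known lower bound. Parts 2 and 3 follow because dp-rank is additive on Cartesian products [KOU] and theories of finite dp-rank are NIP. The examples in part 3 are dp-minimal by [DGL, BL]. The $\varepsilon$ cannot be removed, already for nowhere dense graph classes (see [DMMPT]).

**Outline.** Too many types yield a random point $a$ lying on $d>k$ random "hypersurfaces", that is, definable sets of infinitesimal measure. We define a dimension in $\{0,\dots,k\}$ for $a$ conditioned on partial information. If forgetting information does not raise the dimension, then resampling $a$ keeps it on a thickening of the original hypersurface. Since $d>k$, there are enough such resamplings to randomize $a$ completely, which is a contradiction. Sections 3–5 supply the model theory, Section 6 supplies the finite combinatorics, and Section 7 combines them.

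## 2. Standard facts

We work in a monster model $\mathbb U$ of a complete NIP theory. General references are in [S1].

**Extraction.** Given infinite sequences and a set $A$, there are mutually $A$-indiscernible sequences satisfying every formula over $A$ that holds for all choices of increasing tuples from the given ones. Consequently, if a sequence is $A$-indiscernible and $b$ is any tuple, the sequence is $Ab'$-indiscernible for some $b'\equiv_A b$.

**NIP.** No formula alternates infinitely often on an indiscernible sequence. Among mutually $A$-indiscernible sequences, at most $|T|+|b|$ fail to be $Ab$-indiscernible.

**Shrinking.** Suppose $T$ and $b$ are countable. Every indiscernible sequence has a countable set of cuts such that the type over $b$ of an increasing tuple depends only on the positions of its indices relative to these cuts.

**Dp-rank** [KOU]. Dp-rank is subadditive and does not increase when parameters are added. If $\mathrm{dp}(a)\le k$, then among finitely many mutually $A$-indiscernible sequences, all but $k$ remain mutually indiscernible over $Aa$. An *$(r,n)$-pattern* in $\pi$ for formulas $\varphi_1,\dots,\varphi_r$ is an array $(b^j_t)_{j\le r,t\le n}$ such that, for each $f:[r]\to[n]$, some $a\models\pi$ satisfies $\varphi_j(a,b^j_t)\iff t=f(j)$. We have $\mathrm{dp}(\pi)\ge r$ exactly when some formulas have $(r,n)$-patterns for all $n$.

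**VC classes.** For any finitely supported probability measure, a family of bounded VC-dimension has a $\tau$-dense subfamily of size $O(\tau^{-D})$ in the symmetric-difference metric. There is also a set of bounded size meeting every member of measure at least $\tau$. These bounds do not depend on the measure.

**Uniform definability** [EK]. If $\varphi(x,y)$ is NIP in every completion of $T$, there are $m$ and $\psi(x,z)$ with the following property in all models. For every finite set $A$ of at least two $x$-tuples and every $b$, some $c\in A^m$ satisfies $\varphi(A,b)=\psi(A,c)$.

## 3. A rigidity theorem for indiscernible sequences

A *process* is an indiscernible sequence $x=(x(t))_{t\in\mathbb Q}$ of possibly infinite tuples. Processes considered together are always jointly indiscernible, that is, they are sets of coordinates of one process. Juxtaposition and $\subseteq$ refer to these sets of coordinates. By extraction, two processes can be amalgamated over a common subprocess. We use this without comment to add new processes.

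Write $x\perp y$ if $x$ and $y$ are mutually indiscernible. Call a family *independent* if its members are mutually indiscernible. Write $x\triangleright y$ if $x\perp u$ implies $y\perp u$ for every process $u$ that can be added.

A *$p$-family of size $w$* is an independent family $(f;e_1,\dots,e_w)$ such that $p\perp f$ and $p\not\perp fe_i$ for all $i$. Here $f$ may be empty.

**Lemma 3.1.**

(a) *If $x\perp y$ and $xy$ is indiscernible over $A$, then $x,y$ are mutually indiscernible over $A$.*

(b) *If $x\perp y$ and $xy\perp z$, then $x,y,z$ are independent.*

(c) *If $x\perp y$ and $yz$ is a process, there is $z'\equiv_y z$ with $x\perp yz'$.*

(d) *Let $x,y\subseteq W$ and $W_{\rm out}=(W(t))_{|t|\ge1}$. Then $x\perp y$ if and only if $(y(t))_{|t|<1}$ is indiscernible over $x(0)W_{\rm out}$.*

(e) *Every $p$-family has size at most $\mathrm{dp}(p(0))$.*

(f) *For all $x,y$ there is $F$ with $x\perp F$ and $xF\triangleright y$.*

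*Proof.* (a) The type over $A$ of finite parts of $x$ and $y$ depends only on how their indices interleave. Any two interleavings are joined by moves that change the relative position of one $x$-index $s$ and one $y$-index $t$, inside an interval containing no other index.

Suppose such a move changes the type. Then, throughout that interval, some $\chi(x(s),y(t),b)$ has one truth value for $s=t$ and the other for $s<t$ (or for $s>t$). Take increasing pairs $(s_n,t_n)$ alternately of these two kinds. The sequence $(x(s_n),y(t_n))_n$ is indiscernible because $x\perp y$. This contradicts NIP.

Part (b) follows from (a) with $A=z$. For (c), extract mutually indiscernible sequences from $x$ and $yz$.

(d) The forward direction is (a) on $(-1,1)$. Conversely, the condition and the indiscernibility of $W$ show that each move described in (a) preserves types.

(e) By (b), $pf\not\perp e_i$. On $(-1,1)$ the $e_i$ are mutually indiscernible over $f(0)W_{\rm out}$, by (a). By (d), none remains indiscernible when $p(0)$ is added.

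(f) Choose $u_\alpha$ with $xu_{<\alpha}\perp u_\alpha$ and $y\not\perp u_\alpha$ for as long as possible. The argument for (e), together with NIP, bounds the length. Let $F$ be the union. ∎

We use (b) freely to regroup independent families. In particular, a member $x$ of an independent family may be replaced by any $y$ with $x\triangleright y$. Also, if $q\subseteq Z$, then
$$qF\triangleright y,\quad F\perp Z,\quad u\subseteq Z,\quad u\perp q\qquad\Longrightarrow\qquad u\perp y. \tag{1}$$

**Theorem 3.2.** *Let $\mathfrak b=(L,(p_s)_{s<\omega})$ be a process whose rows $(p_s(t))_{s<\omega}$, for $t\in\mathbb Q$, are mutually indiscernible over the whole sequence $L$. Suppose that $p_0(0)$ and all finite subtuples of $L(0)$ have finite dp-rank. If $L\triangleright p_0$, then $p_0\triangleright p_1$.*

Informally, an infinite family of distinct directions $p_s$ inside $L$ would generate projective spaces of arbitrarily large dimension. A single element would then have arbitrarily large dp-rank.

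*Proof.* The sequence of processes $(p_s)_s$ is indiscernible over $L$. Suppose $p_0\not\triangleright p_1$. Then $p_0\not\triangleright p_s$ for all $s>0$.

**Step 1: points.** Call a pair $g\subseteq q$ a *point* if there is no independent family $g,u,v$ with $q\not\perp u$ and $q\not\perp v$. For a point,
$$y\perp g\ \text{ and }\ y\not\perp q\qquad\Longrightarrow\qquad yg\triangleright q. \tag{2}$$
We construct points by adapting Hyttinen's weight-one argument [Hy].

Let $(f;e_1,\dots,e_w)$ be a $p_0$-family of maximum size, and put $e'=e_2\cdots e_w$. Starting with $g=f$, we enlarge $g$ while maintaining $p_0\perp g$ and $e_1g\perp e'$.

Suppose $g,u,v$ are independent. By Lemma 3.1(c), move $uv$ over $e_1g$ so that $e_1guv\perp e'$. Maximality says that $(g;u,v,e_2,\dots,e_w)$ is not a $p_0$-family. Thus $p_0\perp gu$ or $p_0\perp gv$, and one of $u,v$ can be added to $g$.

Perform $\omega$ rounds. In each round, let $q'$ be the value of $e_1g$ at the start of the round. Make the enlargement above for as long as there are such $u,v$ both dependent on $q'$. The round ends, as in Lemma 3.1(f).

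By finite character, the final $g$ and $q=e_1g$ form a point, and $p_0\not\perp q$. Choose $h$ with $g\perp h$, $gh\triangleright q$ and $qh\perp e'$. Then $(g;h,e_2,\dots,e_w)$ is again a $p_0$-family.

Repeat this for $e_2,\dots,e_w$. We obtain points $g_i\subseteq q_i$ and a $p_0$-family $(g^*;h_1,\dots,h_w)$ such that
$$g_i\subseteq g^*,\qquad g_ih_i\triangleright q_i,\qquad p_0\not\perp q_i.$$
Choose $G\supseteq g^*$ with $p_0\perp G$ and $p_0G\triangleright g^*h_1\cdots h_w$. Amalgamate all this with $\mathfrak b$ over $p_0$ so that $\mathfrak b\perp G$.

Suppose that, for some $s>0$, we have $p_s\not\perp q_i$ for all $i$. Then $(g^*;h_1,\dots,h_w)$ is a $p_s$-family of maximum size. Given a process $\mathfrak bu$ with $p_0\perp u$, amalgamate over $\mathfrak b$ so that $\mathfrak bu\perp G$. By (1), $u\perp g^*h_1\cdots h_w$. Maximality gives $p_s\perp u$. Hence $p_0\triangleright p_s$, a contradiction.

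So one of the $q_i$ is independent of infinitely many $p_s$. Passing to a subsequence, we have a point $g\subseteq q$ with
$$\mathfrak b\perp g,\qquad p_0\not\perp q,\qquad p_s\perp q\quad(s>0). \tag{3}$$

**Step 2: large circuits.** A *circuit* consists of a process $K$ and finitely many copies $(q^i,g^i)$ of $(q,g)$ such that:

- for each $i$, the family consisting of $K$, $g^i$ and the $q^j$ with $j\ne i$ is independent;
- the family consisting of $K$ and all the $q^j$ is not independent.

Its *size* is the number of copies.

We first find a circuit of size at least three. Choose $g^j$, for $j<\omega$, so that $\mathfrak b,g^0,g^1,\dots$ are independent and $(L,p_{\ge j},g^j)\equiv(L,p_{\ge0},g)$. By Lemma 3.1(c), add $q^j$ with
$$(L,p_{\ge j},g^j,q^j)\equiv(L,p_{\ge0},g,q),\qquad \mathfrak bq^j\perp (g^l)_{l\ne j}.$$
For finite $X\subseteq\omega$, let $\mathcal F_X$ consist of the $q^j$ with $j\in X$ and the $g^j$ with $j\notin X$.

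For $i<j$, the processes $p_j$, $q^i$ and $g^l$ $(l\ne i)$ are independent. Also $p_jg^j\triangleright q^j$ by (2). Thus $\mathcal F_X$ is independent when $|X|\le2$.

Since $L\triangleright p_0$, one fixed finite set of coordinates of $L$ is dependent on every $q^j$. By Lemma 3.1(e), $\mathcal F_X$ is not independent for large $X$. A minimal such $X$ gives a circuit of size at least three, with $K=(g^j)_{j\notin X}$.

Next we enlarge circuits. Let $\mathcal C$ be a circuit of size $n\ge3$, with a distinguished point $g^0\subseteq q^0$. Choose $F$ with $q^0\perp F$ and $q^0F\triangleright\mathcal C$. Amalgamate two copies $\mathcal CF$ and $\mathcal C'F'$ over $q^0$ so that $F'\perp\mathcal C$ and $F\perp\mathcal C'$. To do this, first make $q^0,F,F'$ independent, and then apply Lemma 3.1(c) to each side.

The remaining $2n-2$ points form a circuit together with $KK'g^0$. Indeed, let $q^i\ne q^0$ be a point of $\mathcal C$. The process $Kg^i(q^j)_{j\ne0,i}$ is independent of $q^0$, and hence of $\mathcal C'$ by (1). This gives the first condition, and points of $\mathcal C'$ are symmetric. The second condition holds because $g^0\subseteq q^0$ is a point and $q^0$ depends on both $K(q^j)_{j\ne0}$ and $K'(q'^j)_{j\ne0}$.

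Thus there are arbitrarily large circuits.

**Step 3: attaching copies of $\mathfrak b$.** Take a circuit $K,q^0,\dots,q^n$ with $n>\mathrm{dp}(p_0(0))$. By (3) and Lemma 3.1(f), there is $F\supseteq p_1$ with $q\perp F$ and $qF\triangleright\mathfrak bq$.

For $i=0,\dots,n$ in turn, add $\mathfrak b^i=(L^i,(p^i_s)_s)$ and $F^i$ with $(\mathfrak b^i,F^i,q^i)\equiv(\mathfrak b,F,q)$. Make $F^i$ independent of everything constructed earlier. Repeated use of (1) shows that the following families are independent:
$$K,\ g^0,\ \mathfrak b^1q^1,\dots,\mathfrak b^nq^n; \tag{4}$$
$$K,\ g^i,\ p^i_1,\ \mathfrak b^jq^j\ (0\le j\le n,\ j\ne i),\qquad\text{for each }i\ge1. \tag{5}$$
Put $x=p^0_0$ and $K^*=Kg^0\cdots g^n$. For $1\le i\le n$, put
$$V^i_s=\big(K^*,\ p^i_s,\ (L^j)_{1\le j\le n,\,j\ne i}\big).$$
Then
$$x\perp V^i_1\qquad\text{and}\qquad x\not\perp V^i_0. \tag{6}$$
The first statement follows from (5). If the second failed, (4) would make $K$, $xg^0$, $p^i_0g^i$ and the $L^jg^j$ $(j\ne0,i)$ independent. By (2), $K,q^0,\dots,q^n$ would then be independent, which they are not.

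**Step 4: contradicting the dp-rank.** Let $W$ be the whole process, and let $R^i(t)=(p^i_s(t))_s$. For $1\le i\le n$ and any $t_0$, we claim that $R^i(t_0)$ is indiscernible over
$$(W(t))_{t\ne t_0},\quad K^*(t_0),\quad L^i(t_0),\quad \mathfrak b^j(t_0)\ \ (1\le j\le n,\ j\ne i). \tag{7}$$

Otherwise, a formula $\chi(L^i(t_0),p^i_{\bar s}(t_0),b)$ distinguishes two increasing tuples $\bar s,\bar s'$, where $b$ is a finite tuple from the other parameters in (7). By (4) and Lemma 3.1(a), $\mathfrak b^i$ is indiscernible over $b$ on an interval around $t_0$. So $\chi$ distinguishes $\bar s$ from $\bar s'$ throughout that interval. Take increasing times $t_m$ there, and let $\bar s_m$ alternate between $\bar s$ and $\bar s'$. The sequence $(L^i(t_m),p^i_{\bar s_m}(t_m))_m$ is indiscernible, by the hypothesis on rows. This contradicts NIP and proves the claim.

In particular, $R^1(0),\dots,R^n(0)$ are mutually indiscernible over
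$$A=(W(t))_{t\ne0}\,K^*(0)\,L^1(0)\cdots L^n(0).$$
As $n>\mathrm{dp}(x(0))$, some $R^i(0)$ is indiscernible over $Ax(0)$.

For this $i$, replace $p^i_1(t)$ by $p^i_0(t)$ one time at a time. The claim permits this at $t\ne0$, and the choice of $i$ permits it at $t=0$. Hence $V^i_0$ and $V^i_1$, restricted to $(-1,1)$, have the same type over $x(0)W_{\rm out}$. By Lemma 3.1(d), this contradicts (6). ∎

## 4. From processes to single tuples

We need a form of Theorem 3.2 in which domination is tested against just one sequence. The method of inserting elements into cuts comes from Simon [S2]. In this section the theory is countable.

Let $I$ be a dense linear order without endpoints, with a dense and codense subset $Z$. Assume $(I,<,Z)$ is $\aleph_1$-saturated and strongly $\aleph_0$-homogeneous. Intervals are open and have endpoints outside $Z$. Fix an indiscernible sequence $J$, indexed by $I\setminus Z$, of finite tuples of finite dp-rank.

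An *object* is a countable tuple from $\mathbb U\cup Z$. A *probe* is a family $u=(u_z)_{z\in S}$, with countable *support* $S\subseteq Z$, such that the combined sequence $J+u$ is indiscernible. As an object, a probe includes its support. When we say that a union of probes is a probe, we require their supports to be disjoint.

A *window* around $S$ is a family of disjoint intervals $I_z\ni z$, for $z\in S$. Write $x\perp_J u$ if some window around the support of $u$ satisfies both of the following:

- it contains no point of $x\cap Z$;
- the pieces $(J+u)|I_z$ are mutually indiscernible over $x\cap\mathbb U$ and the part of $J$ outside the window.

Every smaller window then works too. Write $x\triangleright_J y$ if $x\perp_J u$ implies $y\perp_J u$ for every probe $u$.

These relations are invariant under the group $\mathcal G$ of pairs of automorphisms of $\mathbb U$ and of $(I,<,Z)$ that agree on $J$. By saturation, $\perp_J$ has finite character. If $x\perp_J u$, a formula over $Jx$ holds of $u$ exactly when it holds of the tuples from $J$ with sufficiently nearby indices. Thus
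$$x\perp_Ju,\quad x\perp_Ju',\quad \text{equal supports}\qquad\Longrightarrow\qquad u\equiv_{Jx}u'. \tag{8}$$

Shrinking assigns countably many cuts to each object. By saturation, every $z\in Z$ has a neighbourhood containing none of these cuts, except possibly at $z$ itself. For all but countably many $z$ there is no exception.

**Lemma 4.1.**

(a) *For probes $u,v$, we have $x\perp_Ju$ and $xu\perp_Jv$ if and only if $uv$ is a probe and $x\perp_Juv$. In particular, $\perp_J$ is symmetric on probes.*

(b) *If $x\perp_Ju$ and $y$ is an object, some $\sigma\in\mathcal G$ fixing $x$ satisfies $xy\perp_J\sigma u$.*

(c) *For all objects $x,y$ there is a probe $g$ with $x\perp_Jg$ and $xg\triangleright_Jy$.*

(d) *Let $P_i\triangleright_JQ_i$ be finitely many pairs of probes. If $\bigcup P_i$ is a probe and $x\perp_J\bigcup P_i$, the same holds for $\bigcup Q_i$. Moreover, the support of $Q_i$ is contained in that of $P_i$.*

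(e) *If $a$ is a tuple from $\mathbb U$ of finite dp-rank, some probe $p$ with finite support satisfies $p\triangleright_Ja$.*

*Proof.* (a) The reverse direction is immediate. For the forward direction, take disjoint windows. In any formula, replace the entries from the pieces of $v$ by entries of $J$ in the same order, and then use $x\perp_Ju$.

(b) In each interval of a witnessing window, choose a point of $Z$ that does not belong to $xy$ and at which $xy$ has no cut. Compactness gives a probe $u'$ on these points with $xy\perp_Ju'$. Take an automorphism of $(I,<,Z)$, supported in the window, that sends the old support to the new one. The induced map $(x,J,u)\mapsto(x,J,u')$ is elementary.

(c) Choose probes with $xu_{<\alpha}\perp_Ju_\alpha$ and $y\not\perp_Ju_\alpha$ for as long as possible. If this lasted $\omega_1$ steps, shrinking for $J+\bigcup u_\alpha$ over $y$ would give $y\perp_Ju_\alpha$ for some $\alpha$. So it stops at a countable stage, and we take the union.

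(d) Suppose $P\triangleright_JQ$ and $x\perp_JP$. By (c) and (b), choose a probe $h\triangleright_Jx$ with $h\perp_JP$. Symmetry and domination give $h\perp_JQ$, so $x\perp_JQ$. The general case follows by replacing one $P_i$ at a time, using (a). For the assertion about supports, let $x$ be a single point of $Z$.

(e) Put $k=\mathrm{dp}(a)$ and run the construction in (c) with finite probes. Suppose it produces $u_0,\dots,u_k$. Take a window around their supports in which $au_0\cdots u_k$ has cuts only at those supports. Take a second window strictly smaller at both ends of every interval.

All but $k$ of the smaller pieces are mutually indiscernible over $a$ and the part of $J$ outside the smaller window. These include all pieces of some $u_j$. Parameters from $J$ in the other intervals can be moved outside the smaller window without crossing a cut. Hence $a\perp_Ju_j$, a contradiction. ∎

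**Proposition 4.2.** *Let $\ell$ be a countable tuple, and let $(a_s,u_s)_{s<\omega}$ be indiscernible over $J\ell$. Suppose $a_0$ is a finite tuple of finite dp-rank and the $u_s$ are probes with a common support. Then the following cannot all hold:*
$$\ell\triangleright_Ja_0,\qquad a_s\not\perp_Ju_s\ \text{ for all }s,\qquad a_{s'}\perp_Ju_s\ \text{ for all }s'<s.$$

*Proof.* Suppose they do.

**Step 1: replacing tuples by probes.** Choose a finite probe $p\triangleright_Ja_0$. Choose a probe $g$ with $a_0\perp_Jg$ and $a_0g\triangleright_Jp$. Move $(p,g)$ over $a_0$ so that $\ell(a_s,u_s)_s\perp_Jg$. The sequence is then indiscernible over $J\ell g$. Choose a probe $L\triangleright_J\ell g$, and conjugate it over $J\ell g$ so that the sequence is also indiscernible over $J\ell gL$.

By extraction there are probes $p_s$ such that $(a_s,u_s,p_s)_s$ is indiscernible over $J\ell gL$, with each term having the type of $(a_0,u_0,p)$ over that set. Lemma 4.1(a) gives
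$$L\triangleright_J\ell g\triangleright_Ja_sg\triangleright_Jp_s\triangleright_Ja_s.$$
It also gives $a_{s'}g\perp_Ju_s$ for $s'<s$. Therefore $p_{s'}u_s$ is a probe for $s'<s$, whereas $p_su_s$ is not. Fix a finite $J_0\subseteq J$ with $p_0u_1\not\equiv_{J_0}p_1u_1$.

Put $R=(p_s,u_s)_s$ and $\mathfrak b=(L,R)$, and choose a probe $H\triangleright_J\mathfrak b$. We may assume that $H$ and $L$ have the same support $S$. To arrange this, alternate two operations $\omega$ times: extend $L$ to the support of $H$, keeping $R$ indiscernible over $JL$; then extend $H$ to dominate the new $\mathfrak b$.

**Step 2: constructing a process.** Choose a window $(I_z)_{z\in S}$ that avoids $J_0$ and in which $\mathfrak b$ has cuts only at $S$. Let $B$ be the part of $J$ outside it.

Choose points $z(t)\in I_z\cap Z$, increasing with $t\in\mathbb Q$. Choose probes $H(t)$ on $\{z(t):z\in S\}$ whose union is a probe. Let $\mathfrak b(t)$ be the image of $\mathfrak b$ under an element of $\mathcal G$ that fixes $B$, moves indices only inside the window, and sends $H$ to $H(t)$.

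Select one probe from each of finitely many $\mathfrak b(t)$. By Lemma 4.1(d), their union $v$ is a probe, and $\mathfrak b(t_0)\perp_Jv$ for every other time $t_0$. This has two consequences.

**(A)** Over $B$, the tuple $(\mathfrak b(t_0),(L(t))_{t\ne t_0})$ has the type of $\mathfrak b$ together with entries of the pieces $J|I_z$ in the corresponding order. These entries lie to the left of $z$ for $t<t_0$ and to its right for $t>t_0$.

**(B)** For any choices $s'(t)<s(t)$, the sequence $(p_{s'(t)}(t),u_{s(t)}(t))_t$ has the same type over $B$ as the corresponding coordinates of $(L(t))_t$.

By (A), each row $R(t)$ is indiscernible over $B$ and all the $L(t')$. Extract mutually indiscernible rows over these parameters. Then extract a $B$-indiscernible sequence in $t$. Both extractions preserve (A) and (B).

Name $B$ by constants. The resulting process $(L,(p_s)_s)$ satisfies the hypotheses on rows and dp-rank in Theorem 3.2. By (B), $p_0\perp u_1$. For $t\ne t'$, (A) and (B) give
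$$p_1(t)u_1(t')\equiv_Bp_0(t)u_1(t)\not\equiv_Bp_1(t)u_1(t).$$
Thus $p_1\not\perp u_1$, and so $p_0\not\triangleright p_1$.

**Step 3: domination as processes.** We show that $L\triangleright p_0$, which contradicts Theorem 3.2.

Let $v\perp L$ be a process. Stretch $(L,p_0,v)$ so that it is indexed by an interval $I'$ of $I$. Identify $(I',Z)$ with each $(I_z,Z)$. After an automorphism over $B$, the sequences $(L_z(t))_{t\in I'\setminus Z}$ are the pieces $J|I_z$. By (A), for $t\in I'\cap Z$ the pair $(L(t),p_0(t))$ is a $\mathcal G$-conjugate of the original pair of probes. Hence $L(t)\triangleright_Jp_0(t)$.

By Lemma 3.1(a), the sequences $L_z$ are mutually indiscernible over $Bv$. So for any finite part $v_0$ of $v$ and any finite $X\subseteq I'\cap Z$, we have $v_0\perp_J\bigcup_{t\in X}L(t)$. Lemma 4.1(d) gives $v_0\perp_J\bigcup_{t\in X}p_0(t)$.

By (8) and indiscernibility, the sequence $p_0$ has the same type over $Bv$ as the corresponding coordinates of $L$. Therefore $p_0\perp v$. ∎

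## 5. A dimension

Fix a countable model $M_0$ of a countable NIP theory. All tuples and sequences in the following definition are countable.

Write $E\downarrow C$ if $\mathrm{tp}(E/M_0C)$ is finitely satisfiable in $M_0$. We use the usual properties of coheirs: extension, transitivity, and invariance over $M_0$. By invariance, sequences within $C$ that are mutually indiscernible over $M_0C_0$, where $C_0\subseteq C$, remain so when such an $E$ is added.

For a finite tuple $a$ of finite dp-rank, let $\dim(a/C)$ be the largest $r$ for which there are infinite sequences $E=(E_1,\dots,E_r)$ such that:

- they are mutually indiscernible over $M_0C$;
- $E\downarrow C$;
- none of them is indiscernible over $M_0a$.

Then $0\le\dim(a/C)\le\mathrm{dp}(a)$, and enlarging $C$ cannot increase the dimension.

**Proposition 5.1.** *Let $\bar D=(c_s,c_s^\circ,J_s)_{s\in\mathbb Z}$ be indiscernible over $M_0C$. Here $c_s$ is a finite tuple of finite dp-rank, $J_s$ is a sequence indexed by $\mathbb Z\setminus\{0\}$, and $J_s+c_s^\circ$ denotes insertion at $0$. Suppose that:*

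1. *$(c_s^\circ,J_s)_s\downarrow C$ and $J_0\downarrow ac_0^\circ$;*
2. *for $s\ne0$, we have $c_s\equiv_{M_0a}c_s^\circ$, and $J_s+c_s^\circ$ is indiscernible over $M_0a$;*
3. *$c_0\not\equiv_{M_0a}c_1$.*

*Then $\dim(a/C\bar D)<\dim(a/C)$.*

*Proof.* Name $M_0$ by constants. Suppose both dimensions equal $r$. Let $E$ witness $\dim(a/C\bar D)=r$, and put $\ell=CE$. Then $\bar D$ is indiscernible over $\ell$.

The sequence $(c_s^\circ,J_s)_s$ must be indiscernible over $a$. Otherwise, adding it to $E$ would give $\dim(a/C)>r$. Consequently $J_0+c_0^\circ$ is indiscernible over $a$, and
$$ac_s\equiv ac_0^\circ\quad(s\ne0),\qquad ac_0\not\equiv ac_0^\circ.$$
Shift $\bar D$ by automorphisms over $\ell$, carrying $a$ along, and extract. This gives an $\ell$-indiscernible sequence $(a_s,u_s)_{s<\omega}$ with
$$a_s\equiv_\ell a,\qquad a_su_s\equiv ac_0,\qquad a_{s'}u_s\equiv ac_0^\circ\quad(s'\ne s).$$

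Stretch $J_0$ to a sequence $J$ indexed by $I\setminus Z$, so that inserting $c_0^\circ$ at some $z_0\in Z$ gives an $a$-indiscernible sequence. We still have $J\downarrow ac_0^\circ$. By coheir extension, assume
$$J\downarrow a\,c_0^\circ\,\ell\,(a_s,u_s)_s.$$
By invariance, $(a_s,u_s)_s$ is indiscernible over $J\ell$. Also, each $u_s$ is a probe at $z_0$, and $a_{s'}\perp_Ju_s$ for $s'\ne s$. By (8), $a_s\not\perp_Ju_s$.

Proposition 4.2 now provides a probe $v$ with $\ell\perp_Jv$ and $a_0\not\perp_Jv$. Take a window witnessing $\ell\perp_Jv$. Some piece fails to be indiscernible over $a_0b$, where $b$ is a finite tuple from the rest of $J+v$. Take a countably infinite subsequence witnessing this failure, and append $b$ to each term. Call the result $E_{r+1}$.

This sequence is indiscernible over $\ell$ but not over $a_0$. Each finite part has the type over $\ell$ of a tuple from $J$, so $E_{r+1}\downarrow CE$. By invariance and transitivity, $(E,E_{r+1})$ witnesses $\dim(a_0/C)>r$. This contradicts $a_0\equiv_Ca$. ∎

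## 6. Two finite lemmas

### Hypersurfaces and expanding partitions

**Lemma 6.1.** *Fix $k\in\mathbb N$ and $\varepsilon>0$. For infinitely many $n$, let $A$ be a family of at least $n^{k+\varepsilon}$ subsets of a set $B$ of size at most $n$, with uniformly bounded VC-dimension.*

*Along a subsequence there are constants $d>k$, $j$ and $0<\alpha\le1$ with the following property. For each $n$ there are a finite probability space $\Omega$, random elements $a\in A$ and $b_1,\dots,b_d\in B$, and partitions $\Sigma_S$ of $\Omega$ for $S\subseteq[d]$, such that:*

(i) *$\Sigma_S$ refines $\Sigma_{S'}$ when $S\subseteq S'$. The partition $\Sigma_{[d]}$ is trivial. If $l\notin S$, then $b_l$ is constant on the cells of $\Sigma_S$.*

(ii) *Let $i,i'\notin S$ be distinct, and let $\Gamma$ be a cell of $\Sigma_{S\cup\{i,i'\}}$. If $X,Y\subseteq\Gamma$ are unions of cells of $\Sigma_{S\cup\{i\}}$ and $\Sigma_{S\cup\{i'\}}$ respectively, then*
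$$\mathbb P(X\cap Y\mid\Gamma)\le8\big(\mathbb P(X\mid\Gamma)\,\mathbb P(Y\mid\Gamma)\big)^{1/(2-\alpha)}.$$

(iii) *For each $l$ and $b\in B$ one can choose $b^1,\dots,b^j\in B$ as follows. Let $N_l(b)$ be the set of members of $A$ separating $b$ from some $b^i$. Then $\max_b\mathbb P(a\in N_l(b))=o(1)$, but*
$$\mathbb P\big(a\in N_l(b_l)\text{ for all }l\big)\ge2^{-d-2}.$$

*Proof.* **Cubes.** This step uses the Hamming-graph argument that also appears in [DMMPT].

Relative to sets $B=B_0\supseteq B_1\supseteq\dots\supseteq B_j$, a *$j$-cube* consists of distinct elements $b_l\in B_l$, for $1\le l\le j$, and members $a_e\in A$, for $e\in\{0,1\}^j$, such that:

- $b_l\in a_e$ if and only if $e_l=1$;
- the trace of $a_e$ on $B_l\setminus\{b_1,\dots,b_l\}$ depends only on $e_{l+1},\dots,e_j$.

The *trace of the cube* is the common trace on $B_j\setminus\{b_1,\dots,b_j\}$. We maintain $w_j$ cubes with distinct pairs $(\bar b,\text{trace})$, starting with $w_0=|A|$. Stop if at least $w_j/2$ different tuples $\bar b$ occur.

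Otherwise let $\mathcal T_{\bar b}$ be the family of traces occurring with $\bar b$. Then $\sum_{\bar b}(|\mathcal T_{\bar b}|-1)\ge w_j/2$. Call two sets an *edge* if they differ in exactly one element.

Reveal $B_j$ in random order. At step $m$, the number of restrictions of $\mathcal T_{\bar b}$ increases by the number of edges in the direction of the new element. In expectation, this is $1/m$ times the total number of edges of the restricted family. Summing over $m$ and $\bar b$, we find $B_{j+1}\subseteq B_j$ on which the restricted families have at least $w_j/(2+2\ln n)$ edges in total. Each edge joins two $j$-cubes into a $(j+1)$-cube.

The elements $b_l$ of a cube are shattered, so the construction stops after boundedly many steps. For large $n$ we obtain a set $Q_0\subseteq B^j$ of at least $n^{k+\varepsilon/2}$ tuples, each carrying a cube.

Put $\gamma=\varepsilon/(4j)$. Choose $\Lambda\subseteq[j]$ minimal such that the projection $Q$ of $Q_0$ to $\Lambda$ has size at least $|Q_0|n^{-\gamma(j-|\Lambda|)}$. Then $d=|\Lambda|>k$. Pass to a subsequence on which $j$ and $\Lambda$ are constant, and choose one cube above each $q\in Q$.

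Give $Q$ the uniform measure. For $S\subseteq\Lambda$, let $\Sigma^0_S$ be its partition by the coordinates outside $S$. By minimality, $\Sigma^0_{\{l\}}$ has fewer than $|Q|n^{-\gamma}$ cells. Hence, with probability $1-o(1)$, all $d$ of these cells through $q$ have size at least $n^{\gamma/2}$.

**Partitions.** We use an entropy version of the familiar passage to a maximally dense, and hence expanding, subgraph. Consider systems $(\Sigma_S)$ in which $\Sigma_S$ refines both $\Sigma_S^0$ and every $\Sigma_{S'}$ with $S'\supseteq S$. Choose one maximizing
$$\sum_{l\in\Lambda} H(q\mid\Sigma_{\{l\}})-\alpha\sum_{|S|\ge2}H(q\mid\Sigma_S),\qquad \alpha=\min\{1,\gamma/(16d2^d)\}.$$
Here $H(q\mid\Sigma)$ is the expected natural logarithm of the size of the cell of $q$.

Comparison with the initial system shows that the first sum loses at most $\alpha d2^d\ln n$. The losses are pointwise nonnegative. Call $q$ *good* if all its $\Sigma_{\{l\}}$-cells have size at least $n^{\gamma/4}$. By Markov's inequality, at least half the tuples are good.

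To prove (ii), split every $\Sigma_{S'}$ with $S'\subseteq S\cup\{i,i'\}$ by the indicator $\chi$ of $X\cap Y$. This gives another admissible system. It does not change $\Sigma_{\{l\}}$ for $l\in S$. Maximality and monotonicity of conditional entropy give
$$H(\chi\mid\Sigma_{S\cup\{i\}})+H(\chi\mid\Sigma_{S\cup\{i'\}})\ge\alpha H(\chi\mid\Sigma_{S\cup\{i,i'\}}).$$
Let $x,y,z$ be the probabilities of $X,Y,X\cap Y$ within $\Gamma$, and assume $z>0$. Binary entropy is concave and lies between $u\ln(1/u)$ and $u\ln(1/u)+u$. Therefore
$$z\ln(x/z)+z\ln(y/z)+2z\ge\alpha z\ln(1/z).$$
This rearranges to (ii).

**Hypersurfaces.** Restrict to a cell of $\Sigma_\Lambda$ in which at least half the tuples are good. Let $\Omega$ be the product of this cell with $\{0,1\}^j$, with the uniform measure. Put $a(q,e)=a_e(q)$ and pull back the partitions. Properties (i) and (ii) hold.

A cell of $\Sigma_{\{l\}}$ in $Q$ contains at most one tuple with a given value of $b_l$. Thus, for each fixed $b$,
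$$\mathbb P(q\text{ is good and }b_l=b)\le n^{-\gamma/4}.$$
By the VC packing bound, partition $B_l$ into at most $n^{\gamma/8}$ clusters such that $a$ separates any two members of a cluster with probability $o(1)$, uniformly. Except with probability $o(1)$, a good $q$ has each $b_l$, for $l\in\Lambda$, in a cluster of size greater than $j$.

For $b$ in such a cluster, let $b^1,\dots,b^j$ be distinct other members of the cluster. For all other $b$, put $b^i=b$. This gives the first part of (iii).

Fix $q$ whose $d$ coordinates lie in large clusters. For each $l\in\Lambda$, some $b_l^i$ lies in $B_l\setminus\{b_1,\dots,b_l\}$. Its membership in $a_e$ depends only on $e_{l+1},\dots,e_j$. Reveal the bits in decreasing order. Each of the $d$ required separations then has conditional probability $1/2$. This proves (iii), after identifying $\Lambda$ with $[d]$. ∎

### Small definable sets under strong mixing

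The next lemma combines Dudley's chaining with a weak fractional Helly property. For the relation between fractional Helly numbers and dp-rank, see [CJ]. The essential feature is that $\eta$ does not depend on the formula.

**Lemma 6.2.** *Let $\mathrm{dp}(\pi)\le k$, and put $R=2k+1$ and $\eta=1/(4R)$. Let $\omega,U$ be finitely valued random variables with laws $\mu,\nu$. Suppose that, for some $C\geq1$ and all sets $X,Y$,*
$$\mathbb P(\omega\in X,\ U\in Y)\le C\big(\mu(X)\nu(Y)\big)^{1-\eta}. \tag{9}$$
*Given a formula $\psi$ and functions $a(\omega)\models\pi$ and $c(U)$, put $F_\omega=\{u:\psi(a(\omega),c(u))\}$. Then*
$$\mathbb P\big(U\in F_\omega\text{ and }\nu(F_\omega)\le\theta\big)\le C'\theta^\beta$$
*for all $\theta>0$, where $C',\beta>0$ depend only on the theory, $\pi$, $k$, $\psi$ and $C$.*

*Proof.* Let $\mathcal C$ be either the family of sets $F_\omega$ or the family of differences $F_\omega\setminus F_{\omega'}$. By subadditivity of dp-rank, $\mathcal C$ has no $(R,n_0)$-pattern, for some fixed $n_0$. Say that a family *covers* a tuple if one member contains all its entries.

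**A Helly property.** There are $\xi,\rho>0$ such that, for every probability measure $\lambda$, any subfamily of $\mathcal C$ covering at least $1-\xi$ of $\lambda^R$ has a member of measure at least $\rho$.

Suppose instead that all members have measure less than $\rho$. Sample an $R\times n_0$ array independently from $\lambda$. For each transversal, choose a covering member depending only on that transversal. The probability of failing to obtain a pattern is at most $n_0^R(\xi+Rn_0\rho)$. This is less than one for small $\xi,\rho$, a contradiction.

**Shrinking a family.** For $\mathcal N\subseteq\mathcal C$, let $\Phi(\mathcal N)$ be the maximum of $\mathbb P(U\in N(\omega))$ over all functions $N(\cdot)$ into $\mathcal N$. Suppose $|\mathcal N|\le K$ and $\Phi(\mathcal N)\ge p>0$. We claim that some $\mathcal N'\subseteq\mathcal N$ satisfies
$$|\mathcal N'|=O(p^{-4R}K^{1/2}),\qquad \Phi(\mathcal N')\ge\rho p^2/32. \tag{10}$$

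For a maximizing function, put
$$X_N=\{\omega:N(\omega)=N\},\qquad m_N=\mu(X_N),\qquad w_N=\mathbb P(\omega\in X_N,\ U\in N).$$
Keep only those $N$ with $w_N\ge pm_N/4$ and $m_N\ge p/(4K)$. Their total $w_N$, and hence their total $m_N$, is at least $p/2$.

Put $G=(32C)^2p^{-4}K^{2\eta}$ and
$$Y_N=\{u\in N:\mathbb P(\omega\in X_N,\ U=u)>Gw_N\nu(u)\}.$$
Then $\nu(Y_N)\le1/G$. By (9),
$$\mathbb P(\omega\in X_N,\ U\in Y_N)\le Cm_N(4K/p)^\eta G^{-1/2}\le w_N/2.$$
Let $\lambda_N$ be the law of $U$ conditioned on $\omega\in X_N$ and $U\in N\setminus Y_N$. It satisfies $\lambda_N\le2G\nu$.

Choose a retained $N$ with probability proportional to $m_N$. Let $f(\bar u)$ be the probability that it covers $\bar u$. The mixture $\lambda^*=\mathbb E\,\lambda_N^R$ satisfies $\lambda^*\le(2G)^Rf\nu^R$.

Sample $K'=\lceil2(2G)^R/\xi\rceil$ members independently in this way. Since $f(1-f)^{K'}\le1/K'$, some sample $\mathcal N'$ leaves at most $\xi/2$ of $\lambda^*$ uncovered. For at least half the retained $N$, by weight, it therefore covers at least $1-\xi$ of $\lambda_N^R$.

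For each such $N$, the Helly property gives $N'\in\mathcal N'$ with $\lambda_N(N')\ge\rho$. Using $N'$ on $X_N$ contributes at least $\rho pm_N/8$ to $\Phi(\mathcal N')$. Summing proves (10).

**One scale.** Suppose $|\mathcal N|=O(\tau^{-D})$ and all members have $\nu$-measure at most $2\tau$. Put $p=\Phi(\mathcal N)$. Apply (10) a fixed number $h$ of times, where $2^h\ge2D$. For the resulting family use the trivial bound $\Phi(\mathcal N')\le2\tau|\mathcal N'|$. This gives $p^{O(1)}=O(\tau^{1/2})$. Hence $\Phi(\mathcal N)=O(\tau^\beta)$ for some $\beta>0$.

**Chaining.** Assume $\nu$ has full support. Approximate $F_\omega$ within $2^{-i}$ by a member $F_\omega^i$ of a fixed subfamily of size $O(2^{iD})$. The approximations are eventually exact. Thus
$$F_\omega\subseteq F_\omega^{i_0}\cup\bigcup_{i\ge i_0}(F_\omega^{i+1}\setminus F_\omega^i).$$
When $\nu(F_\omega)\le2^{-i_0}$, the one-scale bound applies to each term. Summing the resulting geometric series proves the lemma. ∎

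## 7. Proof of Theorem 1.1

### Setup

By compactness, each instance of NIP and each instance of the bound on patterns follows from finite parts of $T$ and $\pi$. Closing under these finite parts, we may assume that the language is countable.

Suppose the theorem fails for $\varphi$ and $\varepsilon$. For infinitely many $n$, choose a model, a set $B$ of at most $n$ parameters, and a set $A$ of at least $n^{k+\varepsilon}$ realizations of $\pi$ with distinct traces on $B$. By uniform definability, after changing $\varphi$ we may assume $B\subseteq A^m$ for a fixed $m$.

Apply Lemma 6.1 and take a nonprincipal ultraproduct. We obtain a model $M$, an internal set $A\subseteq\pi(M)$, a hyperfinite probability space $\Omega$, a random point $a(\omega)\in A$, and internal partitions $\Sigma_S$. We identify a partition with the random variable giving the cell of $\omega$.

From now on, random variables are internal. "Almost surely", "null" and "positive probability" refer to Loeb measure. We use $\aleph_1$-saturation for internal objects and Keisler's Fubini theorem. Let $\mu$ be the law of $a$.

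For a countable $M_0\prec M$ and an internal partition $\Sigma$, define
$$\delta_\Sigma=\operatorname*{ess\,inf}_C\ \dim(a/C),$$
where $C$ ranges over countable tuples of internal $M$-valued functions of $\Sigma$.

These dimensions are measurable. Indeed, one may use $\omega$-indexed sequences of finite tuples in the definition. Once the formulas and indices witnessing non-indiscernibility are fixed, compactness expresses the existence of the sequences by countably many Borel conditions on $\mathrm{tp}(aC/M_0)$. The infimum is attained, by concatenating countably many tuples $C$.

We have $0\le\delta_\Sigma\le k$, and coarsening $\Sigma$ cannot decrease $\delta_\Sigma$. Enlarging $M_0$ cannot decrease it either, since $C$ may include the larger model. Choose $M_0$ maximizing $\sum_S\mathbb E\,\delta_{\Sigma_S}$; a model containing a maximizing sequence of models does so. Further countable enlargements of $M_0$ then leave every $\delta_{\Sigma_S}$ unchanged almost surely.

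By Lemma 6.1(iii) and inner regularity, there is an internal event $\mathcal E\subseteq\Omega$ of positive probability on which $a\in N_l(b_l)$ for all $l$ and each $\delta_{\Sigma_S}$ has a constant value $r_S$.

A *link at $\Sigma$* is a joint law of $\Sigma$ and a hyperfinitely valued random variable $U$. Given a link, we sample $\omega$ independently of $U$ conditional on $\Sigma$.

A *null family* is a random set $N(U)=\psi(M,c(U))$ that is almost surely $\mu$-null. Here $\psi$ is a fixed formula with parameters from $M$, and $c(U)\in A^m$ for some standard $m$. Call the link *singular* if some null family satisfies
$$\mathbb P\big(\mathcal E\text{ and }a\in N(U)\big)>0.$$

Suppose $\Sigma'$ refines $\Sigma$. A link $(U,\Sigma')$ *coarsens* to $(U,\Sigma)$. A link at $\Sigma$ *refines* to one at $\Sigma'$ by sampling $\Sigma'$ independently of $U$ given $\Sigma$. Refinement does not change the law of $(U,\omega)$, so it preserves singularity.

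For $S\subseteq S'$, write $S\rightsquigarrow S'$ if coarsening from $\Sigma_S$ to $\Sigma_{S'}$ preserves singularity. This relation is transitive.

### Equal dimensions preserve singularity

**Lemma 7.1.** *Let $V_{-n},\dots,V_n$ be independent and identically distributed conditional on $\Sigma$. Let $\Delta$ be a finite set of formulas whose parameters are functions of $\Sigma$. For almost every $(\Sigma,V_0)$, the conditional probability that $(V_s)_{|s|\le n}$ is $\Delta$-indiscernible is positive.*

*Proof.* Let $X_\rho$ be the internal event that this conditional probability is at most $\rho$. By Ramsey's theorem, there is a standard $K$ such that every sequence of length $K$ has a $\Delta$-indiscernible subsequence of length $2n+1$.

Take $K$ conditionally independent samples. By Jensen's inequality, all lie in $X_\rho$ with probability at least $\mathbb P(X_\rho)^K$. A union bound over subsequences bounds this probability by $2^K\rho$. Let $\rho\to0$. ∎

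**Lemma 7.2.** *If $S\subseteq S'$ and $r_S=r_{S'}$, then $S\rightsquigarrow S'$.*

*Proof.* Put $\Sigma'=\Sigma_S$ and $\Sigma=\Sigma_{S'}$. Suppose a link at $\Sigma'$ is singular, witnessed by $\psi(x,c)$ with $c\in A^m$, but its coarsening is not. We construct the data of Proposition 5.1.

Enlarge $M_0$ so that it contains the parameters of $\psi$ and has two further properties:

- Every $M$-definable set of positive $\mu$-measure meets $M_0$.
- For each finite $\Delta$ over $M_0$ and each $n$, almost surely $c$ is the middle term of a $\Delta$-indiscernible sequence of length $2n+1$ whose other terms lie in $M_0\cap A^m$.

The first property follows from the VC facts in Section 2. For the second, Lemma 7.1 with the trivial partition shows that countably many choices of outer terms suffice almost surely. We close under these choices in $\omega$ steps.

Choose a countable tuple $C$ of functions of $\Sigma$ with $\dim(a/C)=\delta_\Sigma$ almost surely.

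Extend an enumeration of $M_0\cap A^m$ to an internal sequence in $A^m$. Let $P_h$ be the set of its first $h$ terms. For any countable tuple $Y$ of random variables and all sufficiently small infinite $h$,
$$\text{almost surely, every finite tuple $e$ from $P_h$ satisfies }e\downarrow Y. \tag{11}$$
To see this, fix a formula $\chi$ over $M_0$. The probability that some $e$ from $P_h$ satisfies $\chi(e,Y)$ increases with $h$. By overspill, for all sufficiently small infinite $h$, its standard part is its limit over standard $h$. Saturation handles all $\chi$ at once.

Choose $h$ as in (11) for $Y=C$. By saturation, there is an internal function $c^\circ$ of $c$, with values in $P_h$, such that $c^\circ\equiv_{M_0}c$ almost surely.

Next choose an infinite $h'\le h$ as in (11) for $Y=(a,c^\circ)$. Saturation and the second property of $M_0$ give a sequence $J$ of internal functions of $c$, indexed by $\mathbb Z\setminus\{0\}$ and with values in $P_{h'}$, such that $J+c^\circ$ is almost surely indiscernible over $M_0$.

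Enumerate the following sets as $F_1(c),F_2(c),\dots$:

- the set $\psi(M,c)$;
- the sets of $x$ for which a given formula over $M_0x$ distinguishes $c$ from $c^\circ$;
- the sets of $x$ for which such a formula distinguishes two given increasing tuples of $J+c^\circ$.

All are null families, because those of the last two kinds almost surely contain no point of $M_0$.

Let $c'$ be a fresh sample of $c$ conditional on $\Sigma$. Since the coarsened link is not singular,
$$\mathbb P\big(\mathcal E\text{ and }a\in F_i(c')\big)=0\qquad\text{for all }i. \tag{12}$$

We claim that there are internal functions $c_s$ of $(\Sigma',c)$, for $s\in\mathbb Z$, with $c_0=c$, such that almost surely:

- $\bar D=(c_s,c^\circ(c_s),J(c_s))_s$ is indiscernible over $M_0C$;
- on $\mathcal E$, we have $a\notin F_i(c_s)$ for all $i$ and all $s\ne0$.

For finitely many requirements, sample the $c_s$ with $s\ne0$ independently given $\Sigma$. Lemma 7.1 says that, for almost every $(\Sigma',c)$, a positive fraction of choices meets the first requirement. By (12), almost all choices meet the second with conditional probability one. So we can choose internally, with failure probability below any prescribed standard error. Saturation proves the claim.

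On the positive-probability event that $\mathcal E$ and $\psi(a,c)$ hold, the hypotheses of Proposition 5.1 hold almost surely. Hence, on this event,
$$\dim(a/C\bar D)<\dim(a/C)=r_{S'}.$$
But $c$ can be represented as a function of $\Sigma'$ and a random variable independent of $\omega$. For each value of that variable, $C\bar D$ is a tuple of functions of $\Sigma'$. Fubini's theorem therefore gives $\dim(a/C\bar D)\ge\delta_{\Sigma'}$ almost surely. Thus $r_S<r_{S'}$, a contradiction. ∎

### Combining two coarsenings

**Lemma 7.3.** *Let $i,i'\notin S$ be distinct. If $S\rightsquigarrow S\cup\{i\}$ and $S\rightsquigarrow S\cup\{i'\}$, then $S\cup\{i\}\rightsquigarrow S\cup\{i,i'\}$.*

*Proof.* Start with a singular link at $\Sigma_{S\cup\{i\}}$. Refine to $\Sigma_S$ and coarsen to $\Sigma_{S\cup\{i'\}}$. Then refine to $\Sigma_S$ and coarsen back. Any finite number of repetitions preserves singularity. It also preserves the joint law of $U$ and $\Sigma_{S\cup\{i,i'\}}$.

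Work inside a cell $\Gamma$ of this last partition. The transitions just described are the conditional expectation operators between the two intermediate partitions.

Fix $p$ with $2-\alpha<p<2$. Let $f,g\ge0$ be measurable for these two partitions respectively, with $\|f\|_p=\|g\|_p=1$. Integrating Lemma 6.1(ii) over level sets gives
$$\mathbb E(fg)\le8\left(\int_0^\infty\min(1,t^{-p})^{1/(2-\alpha)}\,dt\right)^2<\infty.$$
So both operators are bounded from $L^p$ to $L^{p'}$, where $1/p+1/p'=1$, uniformly in $\Gamma$. They are also contractions on $L^1$ and $L^\infty$.

By Riesz–Thorin interpolation, they are bounded from $L^{1/u}$ to $L^{1/\kappa(u)}$, where $\kappa$ is the piecewise linear function through $(0,0)$, $(1/p,1/p')$ and $(1,1)$. Since $\kappa(u)<u$ on $(0,1)$, its iterates there tend to zero. A standard number of repetitions therefore gives an operator from $L^{1/(1-\eta)}$ to $L^{1/\eta}$ with a standard bound. Here $\eta$ is as in Lemma 6.2.

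Apply this operator to the conditional probability of $U\in Y$ given the initial cell. Pair the result with the conditional probability of $\omega\in X$ given the final cell. Both functions take values in $[0,1]$, so Hölder's inequality gives (9) for the final link within every $\Gamma$, with a standard constant.

The final link is singular. Choose a null family $N(U)$ for it such that $\mathcal E\cap\{a\in N(U)\}$ has probability $\zeta>0$. Let $\nu_\Gamma$ be the law of $U$ given $\Gamma$.

Lemma 6.2 transfers to this hyperfinite setting, because its proof uses only a VC bound and the absence of a fixed finite pattern. For a sufficiently small standard $\theta>0$, it gives
$$\mathbb P\big(\omega\in\mathcal E\text{ and }\nu_\Gamma\{u:a(\omega)\in N(u)\}>\theta\big)\ge\zeta/2,$$
where $\Gamma$ is the cell of $\omega$.

If $U$ and $\omega$ are instead sampled independently given $\Gamma$, the event $\mathcal E\cap\{a\in N(U)\}$ thus has probability at least $\theta\zeta/2$. This says that the coarsened link is singular. ∎

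### Conclusion

The numbers $r_S$ are nondecreasing in $S$ and lie in $\{0,\dots,k\}$. Since $d>k$, there is a proper subset $S\subsetneq[d]$ such that
$$r_{S\cup\{i\}}=r_S\qquad\text{for every }i\notin S.$$
Otherwise we could increase $r_S$ strictly $d$ times, starting from the empty set.

Lemma 7.2 gives $S\rightsquigarrow S\cup\{i\}$ for all $i\notin S$. By Lemma 7.3 and induction, $S'\rightsquigarrow S'\cup\{i\}$ for every $S'\supseteq S$ and $i\notin S'$. Hence $S\rightsquigarrow[d]$.

Choose $l\notin S$. The variable $b_l$ is a function of $\Sigma_S$, and the null family $N_l(b_l)$ shows that the link $(b_l,\Sigma_S)$ is singular. Its coarsening to $\Sigma_{[d]}$ is therefore singular.

But $\Sigma_{[d]}$ is trivial. In this coarsened link $a$ is independent of $U$, so every null family contains $a$ with probability zero. This contradiction proves Theorem 1.1. ∎
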